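# Hyperkähler fourfolds from $E_7$, and an obstruction for $E_8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iliev and Manivel proposed to attach a family of hyperkähler fourfolds to each Lie algebra of the exceptional series, and left the types $E_7$ and $E_8$ open. We carry out the construction for $E_7$, starting from a mildly singular Fano variety. It yields a new locally complete family of fourfolds of $K3^{[2]}$ type, with a polarization of square $14$ and divisibility $2$. Their moduli space is therefore unirational. For $E_8$ we show that the construction fails, because the Albert algebra is exceptional.

## 1. Introduction

Few projective hyperkähler fourfolds can be described together with all their polarized deformations. Let $\mathcal M^{(m)}_{2d}$ be the moduli space of fourfolds of $K3^{[2]}$ type with a polarization of Beauville–Bogomolov square $2d$ and divisibility $m$. When nonempty, it is irreducible of dimension $20$. The recent account in [PRRS] lists four cases where the general member has been constructed: $\mathcal M_2^{(1)}$ [OG], $\mathcal M_6^{(2)}$ [BD], $\mathcal M_{22}^{(2)}$ [DV] and $\mathcal M_{38}^{(2)}$ [IR].

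Iliev and Manivel [IM] placed two of these families in a common pattern. A Lie algebra of the exceptional series has a parameter $a$ and a Legendrian variety $C$ of dimension $3a+3$. They ask for a rational Fano variety $X$ of dimension $6a+9$ and index $3a+4$, covered by a family $P$ of copies of $C$, with $\dim P=6a+12$. The cycles contained in a general hyperplane section $X_H$ should form a fourfold $P_H$, made symplectic by the Abel–Jacobi map. They achieved this for $G_2,D_4,F_4,E_6$. For $E_7$ their candidate $OG(6,15)$ has the wrong index, and for $E_8$ they had no candidate.

Let $V$ be a complex quadratic space of dimension $14$, $\Delta$ a half-spin representation, and $S_{14}\subset\mathbf P(\Delta)$ the spinor variety. We regard $R_d=H^0(\mathbf P^1,\mathcal O(d))$ as the polynomials of degree at most $d$ in $t$. Consider the parametrized lines on $S_{14}$ and the parametrized conics on the quadric:
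$$X=\{[s]\in\mathbf P(\Delta\otimes R_1):\ s(t)\in \hat S_{14}\text{ for all }t\}\subset\mathbf P^{127},$$
$$P=\{[v]\in\mathbf P(V\otimes R_2):\ v(t)^2\equiv0\}\subset\mathbf P^{41}.$$
Let $P_0\subset P$ consist of the conics spanning a nondegenerate plane. Using Clifford multiplication, put
$$F_v=\{s\in\Delta\otimes R_1: v(t)s(t)\equiv0\},\qquad C_v=X\cap\mathbf P(F_v).$$

**Theorem 1.**

1. *$X$ is a rational Fano variety of dimension $33$ and index $16$, with Gorenstein terminal singularities in codimension $11$. The $C_v$, for $v\in P_0$, form a $36$-dimensional covering family of spinor varieties $S_{12}$ in its smooth locus.*
2. *For a general hyperplane $H$, the closure $P_H\subset\mathbf P^{41}$ of $\{v\in P_0:C_v\subset H\}$ is a smooth hyperkähler fourfold of $K3^{[2]}$ type. Its polarization has square $14$ and divisibility $2$.*
3. *These fourfolds form a locally complete family. In particular $\mathcal M_{14}^{(2)}$ is unirational.*

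For $E_8$, Theorem 2 shows that the Abel–Jacobi two-form is always degenerate, even if $X$ is allowed singularities away from the cycles. The table of [IM] becomes:

| Type | Fourfolds |
|---|---|
| $G_2$ | lines on a cubic fourfold, $\mathcal M_6^{(2)}$ |
| $D_4$ | Hilbert squares of determinantal quartics |
| $F_4,E_6$ | Debarre–Voisin fourfolds, $\mathcal M_{22}^{(2)}$ |
| $E_7$ | conics attached to a pencil of spinors, $\mathcal M_{14}^{(2)}$ |
| $E_8$ | none |

We depart from [IM] in two respects. Our $X$ is singular, and we do not know whether a smooth one exists in type $E_7$. We also construct the required class on $X_H$ directly, without computing the Hodge numbers of $X_H$.

*Structure of the paper.* Section 2 computes the Pfaffian of the Abel–Jacobi form, and Section 3 applies this to $E_8$. Section 4 shows that $P_H$ is smooth and symplectic. Section 5 finds Fano threefolds and K3 surfaces of genus $8$ among the cycles through a point. Section 6 uses them to finish the proof. The idea of degenerating to a nodal hyperplane section, and looking at the cycles through the node, is borrowed from [DV].

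## 2. Legendrian cycles through two points

Let $a=4$ or $8$, and $n=3a+3$. Let $J$ be the Jordan algebra of Hermitian $3\times3$ matrices over the complexified quaternions or octonions. We recall some facts from [LM].

The homogeneous variety $C\subset\mathbf P(M)$, where $M=\mathbf C\oplus J\oplus J\oplus\mathbf C$, is the closure of the image of $y\mapsto[1,y,y^\#,\det y]$. It has dimension $n$ and index $2a+2$, and $M$ has an invariant symplectic form $\langle\ ,\ \rangle$. The lines through $0\in J$ are spanned by the elements of rank one. If $\infty=[0,0,0,1]$, then $J=\{\langle\infty,\cdot\rangle\ne0\}$, and a general affine line of $J$ closes up to a twisted cubic through $\infty$.

Let $X$ be any variety of dimension $2n+3$ with $K_X=L^{-n-1}$, and let $X_H=\{h=0\}$ for some $h\in H^0(L)$. We work where $X_H$ is smooth. The normal sequence has a class $e_H\in H^1(T_{X_H}\otimes L^{-1})$, and we set
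$$\Omega=e_H^n\in H^n(\wedge^nT_{X_H}\otimes K_{X_H})=H^n(\Omega_{X_H}^{n+2}).$$

*Comment.* Suppose that $X$ is smooth and projective, and that $X_H$ is of K3 type with its class in $H^{n+2,n}$ not coming from $X$. Then $\Omega$ is that class, as in the third step of [IM]. Indeed, $\Omega$ is proportional to the leading Hodge component of the Griffiths residue of $\mathrm{vol}_X/h^{n+1}$. This residue is nonzero, since its period on the vanishing cycle of a node $\sum x_i^2=\tau$ is of order $\sqrt\tau$.

Let $C\subset X_H$ be a cycle with $L|_C=\mathcal O(1)$, and $N$ its normal bundle in $X$. The differential of $h$ gives a sequence
$$0\to N'\to N\xrightarrow{\ \phi\ }L\to0,\qquad \operatorname{rk}N=n+3,\quad \det N=K_C\otimes L^{n+1}=L^{a+2}.\tag{1}$$
Its class $e\in H^1(N'\otimes L^{-1})$ is the image of $e_H$. Hence the Abel–Jacobi image of $\Omega$, on any family of cycles in $X_H$, is given at $C$ by
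$$\omega(s,s')=\int_Cs\wedge s'\wedge e^n,\qquad s,s'\in H^0(N').$$
See [KMM] for formulas of this kind.

**Proposition 1.** *Consider any sequence (1) on $C$. Let $s_1,\dots,s_4\in H^0(N')$, and let $w_1,\dots,w_{2n+2}\in H^0(N)$ map to a basis of $H^0(L)$. Let $d(x,y)$ be the determinant of the values of these $2n+6$ sections in $N_x\oplus N_y$. Then $d=c\,\langle x,y\rangle^{a+2}$ for a constant $c$, and*
$$\operatorname{Pf}\big(\omega(s_i,s_j)\big)\cdot\det\big(\phi(w_j)\big)=\kappa\, c,$$
*where $\kappa\neq0$ depends only on $C$ and on a fixed volume form on $H^0(L)$.*

*Proof.* On the diagonal the matrix has corank at least $n+3$. So $d(\infty,\cdot)$ vanishes at $\infty$ to order at least $n+3=3(a+2)$, which is the degree of $L^{a+2}$ on a twisted cubic. The polynomial $d(\infty,\cdot)/\langle\infty,\cdot\rangle^{a+2}$ on $J$ is thus constant on general affine lines, hence constant. By homogeneity $d=c(x)\langle x,y\rangle^{a+2}$, and the regular function $c$ is constant.

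We may assume that the $\phi(w_j)$ form a fixed basis. Blow up the diagonal of $C\times C$, with exceptional divisor $\mathsf e$. For a bundle $F$ on $C$ with pull-backs $F_1,F_2$, let $F^{[2]}\subset F_1\oplus F_2$ be the locally free sheaf of pairs agreeing along $\mathsf e$. Applying this exact functor to (1) gives a class $e^{[2]}\in H^1(N'^{[2]}\otimes L^{[2]*})$.

Off $\mathsf e$, projection onto $\det N_1'\otimes\det N_2'\otimes L_1^{-n}\otimes L_2^{-n}$ defines a map to the canonical bundle of the blow-up,
$$\mu:\det N'^{[2]}\otimes S^{2n}L^{[2]*}\to K.$$
The first factor contributes a zero of order $n+2$ along $\mathsf e$, and the second a pole of order at most $2n$. Since $K=K_{C\times C}((n-1)\mathsf e)$, the map $\mu$ is regular. We compute
$$I=\int\mu\big(s_1\wedge\dots\wedge s_4\wedge(e^{[2]})^{2n}\big)$$
in two ways.

First split (1) on open sets $U_i$ such that the $U_i\times U_i$ cover $C\times C$. The resulting Čech cocycle for the integrand is pulled back from $C\times C$, as can be checked off $\mathsf e$. On $C\times C$ it represents $\binom{2n}n s_1\wedge\dots\wedge s_4\wedge e_1^ne_2^n$. By the Künneth formula,
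$$I=\pm2\tbinom{2n}{n}\operatorname{Pf}(\omega(s_i,s_j)).$$

Second, $e^{[2]}$ is the image, under the map defined by the $w_j$, of the extension class $e_0$ of the surjection $M^*\otimes\mathcal O\to L^{[2]}$. Choose a Hermitian metric on $M$ and represent $e_0$ by $\bar\partial$ of the orthogonal splitting. Off $\mathsf e$, take local lifts $x,y\in M$, with Gram matrix $G$. The splitting is
$$(\xi_1,\xi_2)\mapsto\eta_1\bar x+\eta_2\bar y,\qquad \eta=G^{-1}\xi.$$
Up to a nonzero constant, $e_0^{2n}$ is then $\eta_1^n\eta_2^n\,\overline{d_0}\,d\bar x\,d\bar y/\det G$, where $d_0$ is the determinant of $\hat T_xC\oplus\hat T_yC\to M$. If $G^{-1}=(g_{ij})$, the coefficient of $\xi_1^n\xi_2^n$ in $\eta_1^n\eta_2^n$ is
$$\sum_k\tbinom nk^2(g_{11}g_{22})^{n-k}|g_{12}|^{2k}>0.$$
Hence $I$ is a fixed nonzero multiple of $\int d\,\overline{d_0}\,\rho$, for a positive density $\rho$ depending only on $C$.

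The section $d_0$ is invariant and does not vanish at $(0,\infty)$. By Schur's lemma it is a nonzero multiple of $\langle x,y\rangle^{a+2}$. So $I$ is a fixed nonzero multiple of $c$. ∎

## 3. The Freudenthal variety and the Albert algebra

Here $a=8$, and $C=E_7/P_7$ is the Freudenthal variety.

**Theorem 2.** *Let $X$ be a variety of dimension $57$ with $K_X=L^{-28}$ on its smooth locus. Let $P$ be a smooth variety, of any dimension, parametrizing Freudenthal varieties in that locus on which $L$ restricts to $\mathcal O(1)$. Let $C\in P_H$ be a cycle along which $X_H$ is smooth, and at which the scheme $P_H$ is smooth of the expected codimension $56$. Then $\omega\wedge\omega=0$ at $C$.*

Thus the fourth and fifth steps of [IM] are incompatible in type $E_8$.

*Proof.* By assumption $\phi:H^0(N)\to H^0(L)$ is onto. If $\omega\wedge\omega\ne0$, Proposition 1 gives a $60$-dimensional space $W$ of sections of the rank $30$ bundle $N$, with $d=c\langle x,y\rangle^{10}$ and $c\neq0$. So $W$ generates the fibre $N_0$ at $0\in J$.

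Let $W_0$ be the kernel of $W\to N_0$, and let $A(y):W_0\to N_0$ be the derivative in the direction $y\in J$. Comparing terms of degree $30$ in $d(0,y)$ shows that $\det A(y)$ is a nonzero multiple of $(\det y)^{10}$. We use $A(1)$ to identify $W_0$ with $N_0$.

Let $y$ have rank one, and put $r=\operatorname{rk}A(y)$. Choose $r$ sections in $W_0$ with independent derivatives along $y$, and $30-r$ sections whose values complete these derivatives to a basis of $N_0$. On the line spanned by $y$, their determinant is a section of $\mathcal O(10)$ vanishing to order exactly $r$. Hence $r\le10$.

A general $y\in J$ is a combination of three orthogonal idempotents $p_i$ of rank one, with sum $1$. The $A(p_i)$ have rank at most $10$ and add up to the identity of $\mathbf C^{30}$. They are therefore the projectors of a direct sum decomposition, and $A(y^2)=A(y)^2$. So $A$ embeds the simple Jordan algebra $J$ into a matrix algebra, contradicting Albert's theorem [Al]. ∎

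## 4. Lines of spinors and conics on a quadric

From now on $a=4$, and $X,P$ are as in the introduction, with hyperplane classes $L$ and $\ell$.

**Lemma 1.** *$X$ is rational of dimension $33$, with Gorenstein terminal singularities along $S_{14}\times\mathbf P^1$. It has a resolution $\tilde X$ with $K_{\tilde X}=-16L+6\mathsf E$, where $\mathsf E$ is the exceptional divisor.*

*Proof.* Write $s=s_0+ts_1$. The open set $s_0\neq0$ is a Zariski locally trivial fibration over $S_{14}$. Over $s_0=1\in\wedge^{\rm ev}\mathbf C^7$, the fibre consists of the $s_1=c+\psi$ with $\psi\in\wedge^2\mathbf C^7$ and $\psi^2=0$. It is the product of a line with the cone over $G(2,7)$. This gives the first assertion.

The lines of $S_{14}$ are given by a rank two bundle $\mathcal S$ on $OG(5,14)$. This Grassmannian has index $8$, and $\det\mathcal S=\mathcal O(-1)$. On $\tilde X=\mathbf P(\mathcal S\otimes R_1)$ we get $\mathsf E=2L-\mathcal O(1)$ and $K_{\tilde X}=-4L-\mathcal O(6)$. ∎

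Since $6\mathsf E$ is effective, $e_H^{15}$ defines a class $\Omega\in H^{17,15}(\tilde X_H)$ for general $H$.

Let $P_1\supset P_0$ be the set of $v\in P$ that vanish nowhere on $\mathbf P^1$. There the differential $V\otimes R_2\to R_4$ of the five equations is onto. So $P_1$ is smooth of dimension $36$, with $K_{P_1}=-32\ell$. The complement $P_1\setminus P_0$ consists of the conics in isotropic planes. It is an irreducible divisor, cut out by the quadric $v'(t)^2$, which does not depend on $t$.

**Lemma 2.** *The $F_v$ form a vector bundle $F$ of rank $32$ on $P_1$, with $c_1(F)=-32\ell$ modulo torsion.*

*Proof.* The kernel of Clifford multiplication on the quadric is a spinor bundle $\mathcal K$, and $F_v=H^0(v^*\mathcal K\otimes\mathcal O_{\mathbf P^1}(1))$. The corresponding $H^1$ vanishes because $\mathcal K(1)$ is globally generated.

There is a sequence $0\to\mathcal K\to\Delta\otimes\mathcal O\to\mathcal K'(1)\to0$, where the other spinor bundle $\mathcal K'$ has the same Chern character in degrees below six. If $\eta$ is the hyperplane class, then in these degrees
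$$\operatorname{ch}\mathcal K=64/(1+e^\eta)=32-16\eta+O(\eta^3).$$
On $P_1\times\mathbf P^1$ we have $\eta=\ell+2p$, with $p$ the class of a point of $\mathbf P^1$. Grothendieck–Riemann–Roch gives $\operatorname{ch}F=\pi_*((1+2p)\operatorname{ch}\mathcal K)=32-32\ell+\cdots$. ∎

For $v\in P_0$, write $V=V_{11}\oplus V_3$ and $\Delta=\Delta_{11}\otimes\mathbf C^2$, where $V_3\simeq\mathfrak{sl}_2$ is spanned by the conic. Then $v(t)=\rho(t)^2$ with $\rho\in\mathbf C^2\otimes R_1$, and $F_v=\Delta_{11}\otimes\rho$. So $C_v=OG(5,11)=S_{12}$ lies in the smooth locus of $X$ and spans $F_v$.

The set $P_0$ is an orbit of $Spin_{14}$, with tangent space
$$W=\mathfrak{so}_{14}/\mathfrak{so}_{11}=V_{12}\otimes V_3,\qquad V_{12}=V_{11}\oplus\mathbf C.$$
Identify $\Delta_{11}$ with both half-spin representations of $V_{12}$. Then $(w_1,w_2,w_3)\in W$ moves $\sigma\otimes\rho$ by $(w_1\sigma,w_2\sigma,w_3\sigma)\in(\Delta\otimes R_1)/F_v$. For $\sigma$ pure, with annihilator $U_\sigma\subset V_{12}$, this map has rank $18$ and kernel $U_\sigma\otimes V_3$.

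It follows that $W$ generates $N$, which completes the proof of Theorem 1(1). It also follows that $F_v^\perp$ generates $N^*\otimes L$. Finally, two general $U_\sigma$ are transverse, so a basis of $W$ has $d\ne0$.

**Lemma 3.** *Let $v\in P_0$. For $h\in F_v^\perp$ outside a subset of codimension at least three, $\phi:N\to L$ is surjective. Whenever it is, $W\to H^0(C_v,L)$ is onto, and $\omega$ is nondegenerate on its kernel.*

*Proof.* The first claim holds because $N^*\otimes L$ is generated of rank $18$, while $\dim C_v=15$.

The map $W\to H^0(L)$ is $(w_i)\mapsto\sum w_i\phi_i$, for three arbitrary spinors $\phi_i\in\wedge^{\rm ev}\mathbf C^6$. We check that it can be onto. Take a basis $x_j,y_j$ of $\mathbf C^6$, put $\theta_j=x_jy_j$, and sum over the cyclic permutations $(j,k,l)$ of $(1,2,3)$:
$$\phi_1=1+\theta_1\theta_2\theta_3,\qquad\phi_2=\sum\theta_j(1+x_kx_l),\qquad\phi_3=\sum\theta_j(j+y_ky_l).$$
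The multiples of $\phi_1$ give $\wedge^1\oplus\wedge^5$. Exterior products with $\phi_2,\phi_3$ then give the twelve cubic monomials divisible by some $\theta_j$. Contractions give the other eight.

Now approximate a given surjective $\phi$ by maps $\phi_\tau$ for which $W\to H^0(L)$ is onto. Choose bases $s_i(\tau)$ of the kernels that converge to independent vectors, and a fixed complement $w_j$. In the formula of Proposition 1, the Pfaffian converges and $c$ has a nonzero limit. So both factors on the left have nonzero limits. ∎

Let $\mathbf A=(\Delta\otimes R_1)^*$, and let $\mathcal Z\subset P\times\mathbf A$ be the closure of $\{(v,h):v\in P_1,\ h\in F_v^\perp\}$. It is irreducible of dimension $132$, and its general fibre over $\mathbf A$ is $P_H$.

**Lemma 4.** *The part of $\mathcal Z$ where $v=l(t)^2u$, with $l\in R_1$ and $u\in V$, has dimension at most $127$. Outside it, $\mathcal Z$ is smooth in codimension $10$, and the locus $v\notin P_1$ has codimension two.*

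*Proof.* Write $V=\mathbf Ce\oplus V_{12}\oplus\mathbf Ce^*$ and $\Delta=\Delta^+_{12}\oplus\Delta^-_{12}$. Locally on $P$ we may assume that $v=fe+w+f^*e^*$ with $f$ monic of degree two. With suitable normalizations, the equation of $P$ is $w^2=ff^*$, and $vs=0$ is equivalent to $ws_+=fs_-$. Thus
$$F_v=\{s_+\in\Delta_{12}^+\otimes R_1: f\text{ divides }ws_+\}.$$
Let $g(s_+)=h(s_+,s_-)$, where $s_-$ is the quotient in the Euclidean division of $ws_+$ by $f$. Then $(h_+,h_-)\mapsto(g,h_-)$ is a linear change of coordinates on $\mathbf A$, depending regularly on $v$.

Unless $v=l^2u$, we can choose the chart so that $f$ has distinct roots $t_1,t_2$. Put $w_i=w(t_i)$. The equations of $P$ become $w_1^2=w_2^2=0$, and $P_1$ is given by $w_1,w_2\neq0$. Evaluation at the $t_i$ gives $F_v=\ker w_1\oplus\ker w_2$ and $g=(g_1,g_2)$. The condition on $h$ is $w_1g_1=w_2g_2=0$. So $\mathcal Z$ is locally the product of a manifold with $\Sigma\times\Sigma$, where $\Sigma$ is the closure of the smooth $27$-dimensional variety
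$$\{(w,g)\in V_{12}\times\Delta_{12}^+: w\ne0,\ w^2=0,\ wg=0\}.$$

The kernel of such a $w$ is a half-spin representation of $Spin_{10}$. Its non-pure elements form one orbit, and each is annihilated by exactly one line. Hence the non-pure $g$ occurring in $\Sigma$ form one orbit $O$, and their annihilators in $V_{12}$ are planes. Over $O$, the variety $\Sigma$ is the total space of this rank two bundle, so it is smooth and $\dim O=25$. Singularities can occur only where $w=0$ and $g\in\hat S_{12}$, which has codimension $11$.

It remains to treat $v=l^2u$. On $\mathcal Z$, the pair $(f,g)$ lies in the closure of the set where $f$ has distinct roots and $g_1,g_2\in\bar O$. This closure has dimension $52$, so its part over the discriminant has dimension at most $51$. Adding $12$ parameters for $u$ and $64$ for $h_-$ gives $127$. ∎

**Proposition 2.** *For general $H$, the variety $P_H$ is a smooth connected symplectic fourfold. The form $\omega$ is a relative symplectic form on the whole smooth locus of $\mathcal Z\to\mathbf A$.*

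*Proof.* By Lemmas 3 and 4, $P_H$ is a nonempty smooth fourfold, contained in $P_1$ outside codimension two. By Lemma 2 its canonical class is torsion. The closure of the universal cycle in $P_H\times\tilde X_H$ transforms $\Omega$ into a holomorphic two-form extending $\omega$. By Lemma 3, $\omega^2$ is nonzero on each component, so it vanishes nowhere.

Lemma 3 describes an open set of $\mathcal Z$ on which $\mathcal Z\to\mathbf A$ is smooth and $\omega$ is symplectic. The only divisor in its complement is the preimage of $P_1\setminus P_0$. This divisor dominates $\mathbf A$, since the quadric $v'^2=0$ meets $P_H$ in a threefold. So neither $\omega$ nor $1/\omega^2$ has a polar divisor, which proves the second assertion.

Moreover $\mathcal Z\to\mathbf A$ is smooth in codimension one. After normalizing $\mathcal Z$, the finite part of its Stein factorization is therefore étale over $\mathbf A$ by purity, hence trivial. So $P_H$ is connected. ∎

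## 5. The cycles through a point

The smooth locus of $X$ is homogeneous under $Spin_{14}\times SL_2$. Fix a point $x$ in it. We can write $\Delta=\wedge^{\rm ev}(U\oplus B)^*$ and $x=1+t\epsilon^*$, where $\dim U=5$, $\dim B=2$, and $\epsilon$ generates $\wedge^2B$. We also fix $\wedge^5U\simeq\mathbf C$.

The annihilators of the $x(t)$ form a bundle $\mathcal U=U\otimes\mathcal O\oplus B\otimes\mathcal O(-1)$ on $\mathbf P^1$. The conics $v$ with $x\in F_v$ form the linear space
$$\Pi=\mathbf P H^0(\mathcal U(2))=\mathbf P^{18},\qquad v=u+b,\quad u=u_0+u_1t+u_2t^2,\quad b=b_0+b_1t.$$
The bundle $\Delta\otimes\mathcal O(1)$ is filtered with quotients $\wedge^{2i}\mathcal U^*$. On the affine line the filtration is split by $\theta\mapsto x\wedge\theta$. So $\Delta\otimes R_1$ is filtered with quotients $H^0(\wedge^{2i}\mathcal U^*)$, of dimensions $1,33,75,19$. The first two make up $\hat T_xX$, and the last is $H^0(\mathcal U(2))$.

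Let $\Pi_1=\Pi\cap P_1\cap\{b\ne0\}$. For $v\in\Pi_1$, the bundle $\mathcal G=\mathcal U/v$ has degree zero, and $h^0(\mathcal G^*(-1))=2-\operatorname{rk}b$. So $\mathcal G$ is $\mathcal O^6$ or $\mathcal O(1)\oplus\mathcal O^4\oplus\mathcal O(-1)$. Hence $F_v$ is filtered with quotients $H^0(\wedge^{2i}\mathcal G^*)$, of dimensions $1,15,15,1$. The last is the line $\mathbf Cv$.

Denote by $\mathcal T$ and $\mathcal T_4$ the two bundles of rank $15$ on $\Pi_1$. Pushing forward the Koszul complex of $v$ gives
$$c_1(\mathcal T)=(-23+2\cdot5)\ell=-13\ell,\qquad c_1(\mathcal T_4)=(-135+2\cdot117-3\cdot51+4\cdot9)\ell=-18\ell.\tag{2}$$

Let $h_0$ be a general linear form vanishing on $\hat T_xX$. It induces a general linear form $k$ on $H^0(\wedge^4\mathcal U^*)$. Let $Y\subset\Pi$ be the closure of the zero locus of $k$, viewed as a section of $\mathcal T_4^*$ on $\Pi_1$. Let $S\subset Y$ be the closure of the zero locus of $h_0$, viewed as a section of $F^*$ on $\Pi_1$.

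### Equations

By Serre duality, $k$ is a Čech cocycle of $\wedge^4\mathcal U(-2)$:
$$k=(\alpha_0t^{-1}+\alpha_1t^{-2}+\alpha_2t^{-3})\epsilon+\beta_0t^{-1}+\beta_1t^{-2}+\gamma t^{-1},$$
with $\alpha_i\in\wedge^2U$, $\beta_j\in\wedge^3U\otimes B$ and $\gamma\in\wedge^4U$. Products here are exterior products. For $v\in\Pi_1$ we use the exact sequence
$$0\to\wedge^4\mathcal G(-2)\xrightarrow{v}\wedge^5\mathcal U\xrightarrow{v}\wedge^6\mathcal U(2).$$
The cocycle $vk$ vanishes in $H^1(\wedge^5\mathcal U)$ exactly on the linear space
$$\Lambda=\Big\{\sum u_i\alpha_i\epsilon+\sum b_j\beta_j=0\Big\}.$$
For $v\in\Lambda$, let $(vk)_+$ be the polynomial part of $vk$. Then $v(vk)_+$ is a global section of $\wedge^6\mathcal U(2)$. Write it as $Q\epsilon+Q'$, where $Q\in\wedge^4U$ and $Q'\in\wedge^5U\otimes B\otimes R_1$ are quadratic in $v$. These satisfy
$$uQ\epsilon+bQ'=0.\tag{3}$$

Since $H^0(\wedge^5\mathcal U)=\wedge^5U$, a point $v\in\Pi_1$ lies on $Y$ if and only if
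$$v\in\Lambda,\qquad Q=0,\qquad Q'=zb\ \text{ for some scalar }z.\tag{4}$$
When $\det b\neq0$, the last condition follows from (3). We record three consequences of the definition.

- $Q$ depends on $\gamma$ only through the term $\gamma\det b$.
- If $b=0$, then $Q=u_0(u_1\alpha_0+u_2\alpha_1)$.
- If $b=0$ and $u_0=0$, then $Q'=t\,u_1u_2\beta_1$.

**Lemma 5.** *For general $\alpha$, the space $\Lambda_0=\Lambda\cap\{b=0\}$ has dimension five and determines $\alpha$ up to a scalar. The scheme $\{Q=0\}\subset\mathbf P(\Lambda_0)$ is a rational normal quartic $\Gamma$. It is parametrized by sending $t_0\in\mathbf P^1$ to the unique $u\in\mathbf P(\Lambda_0)$ vanishing at $t_0$, and the coefficients of this $u$ span a plane.*

*Proof.* For every $\alpha$ and $t_0$, some nonzero $u\in\Lambda_0$ vanishes at $t_0$. It suffices to check this for $t_0=0$ and a general pair $(\alpha_1,\alpha_2)=(e_1e_3+e_2e_4,\ e_1e_4+e_2e_5)$, where $(u_1,u_2)=(e_1,e_2)$ works. Such a $u$ satisfies $Q=0$. By semicontinuity it is now enough to prove the lemma for one $\alpha$.

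Take $U=R_4$ and $\alpha$ invariant under $SL_2$. The $\alpha_i$ are then a weight basis of $\mathfrak{sl}_2\subset\wedge^2U=R_2\oplus R_6$. The transpose of $u\mapsto\sum u_i\alpha_i$ is $\psi\mapsto(\psi\alpha_i)$. Since $\alpha_1$ has rank four, $\alpha_1^2\ne0$ and multiplication by $\alpha_1$ has rank five. So the kernel of the transpose contains neither $R_2$ nor $R_6$, and is zero. Thus
$$\Lambda_0=\{\mathsf n(t)w:w\in R_4\},$$
where $\mathsf n(t)$ parametrizes the conic of nilpotents in $\mathfrak{sl}_2$.

For $w$ of weight zero, $Q=u_0u_2\alpha_1\ne0$. By equivariance, $Q$ is a nonzero multiple of the Hessian of the binary quartic $w$. It vanishes exactly on fourth powers, which are the $w$ killed by some $\mathsf n(t_0)$. Its differential there has rank three. This proves the assertions on $\Gamma$.

Suppose that $\sum u_i\alpha_i'=0$ on $\Lambda_0$. Then $u_0u_1u_2\alpha'_i=0$. The products $u_0u_1u_2$ span a nonzero submodule of $\wedge^3U$ orthogonal to $\mathfrak{sl}_2$, which must be $R_6$. So $\alpha_i'\in\mathfrak{sl}_2$, and $\alpha'$ comes from an endomorphism of $R_2$ preserving $\Lambda_0\subset U\otimes R_2$. These endomorphisms form an $SL_2$-stable algebra, which is either $\mathbf C$ or $\operatorname{End}R_2$. The second case is excluded because $3$ does not divide $5$. ∎

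In particular $\mathbf P(\Lambda)=\mathbf P^8$, and $b:\Lambda\to B\otimes R_1$ is onto. Let $\mathcal B=\{Q=0\}\subset\mathbf P^8$.

**Lemma 6.** *$Q'$ vanishes nowhere on $\Gamma$. Near $\Gamma$, the scheme $\mathcal B$ is a smooth threefold contained in $\{\det b=0\}$, and $N_{\Gamma/\mathcal B}=\mathcal O_{\mathbf P^1}(-3)^{\oplus2}$. Its tangent spaces along $\Gamma$ project onto the lines of one ruling of the quadric $\det b=0$ in $\mathbf P^3$.*

*Proof.* At the point $t_0=0$ we have $Q'=t\,u_1u_2\beta_1$, and its vanishing imposes two conditions on $\beta$. So for general $\beta$, at every point of $\Gamma$, $Q'$ is the product of the linear form vanishing at $t_0$ with a generator of a line $B_{t_0}\subset B$. Since $Q'$ has degree $8$ on $\Gamma$, these lines form a bundle of degree $-7$.

Differentiating (3) shows that tangent vectors to $\mathcal B$ satisfy $\dot b\in B_{t_0}\otimes R_1$. Those with $\dot b=0$ are tangent to $\Gamma$. As $\mathcal B$ has dimension at least three at each point, it is smooth along $\Gamma$, with normal bundle $\mathcal O_{\mathbf P^1}(4-7)\otimes R_1$.

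If $\det b$ did not vanish identically on the germ of $\mathcal B$, then (3) would make $b$ proportional to $Q'$ on it. The vectors $\dot b$ would then span only a line. ∎

**Proposition 3.** *$Y$ is a smooth Fano threefold of Picard number one, with $-K_Y=\ell$ and $\ell^3=14$. It does not meet $\{b=0\}$.*

*Proof.* By Bertini, $Y$ is the closure of $\mathcal B\cap\{\det b\ne0\}$. By Lemma 6 it avoids $\{b=0\}$.

*Smoothness.* Near a point with $b\ne0$, write $\mathcal U=\mathcal O(-1)\oplus\mathcal U'$ and $v=(f,w)$, where $0\neq f\in R_1$ has root $t_1$. As in Lemma 4,
$$H^0(\wedge^4\mathcal G^*)=\{\theta\in H^0(\wedge^4\mathcal U'^*):\iota_{w(t_1)}\theta(t_1)=0\},$$
and evaluation at $t_1$ maps $H^0(\wedge^4\mathcal U'^*)$ onto the fibre. The same change of coordinates shows that the universal $Y$ is locally the product of a manifold with the closure of
$$\{(w,g)\in\mathbf C^6\times\wedge^2\mathbf C^{6*}:w\ne0,\ \iota_wg=0\}.$$
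Over the forms of rank four, this closure is a vector bundle of rank two. So it is smooth in codimension six, and $w=0$ has codimension two. Hence $Y$ is smooth and $Y\setminus\Pi_1$ is at most a curve. By (2), $K_Y=-19\ell+18\ell=-\ell$.

*Degree.* Consider the $\mathbf P^5\subset\mathbf P^8$ where $b$ is a multiple of a fixed general element. By Lemma 6 and the generality of $\gamma$, the five quadrics cut out on it the reduced curve $\Gamma$ and a disjoint reduced finite set. The curve contributes $(10-6)\cdot4+2=18$ to the intersection number $32$ [Fu, Example 9.1.1]. So $b:Y\to\mathbf P^3$ has degree $14$.

The components of $Y$ are conjugate under monodromy. Their common anticanonical degree is even, at least four, and divides $14$. So $Y$ is connected.

*Picard number.* Over $\Pi_1$ the universal $Y$ is a vector bundle. Hence the Picard group of the generic fibre, over the function field of the parameter space, is generated by $\ell$. By [Pr, Theorem 1.2], a smooth Fano threefold with Picard number greater than one, and Galois-invariant Picard rank one, has degree $12,20,24,28,30$ or $48$. So $Y$ has Picard number one. ∎

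By the theorem of Gushel and Mukai [Mu], the anticanonical model of $Y$ is a transverse section $G(2,6)\cap\mathbf P(L_{10})$. These threefolds have finite automorphism groups [KPS] and $15$ moduli, and their family over an open subset of $G(10,15)$ is versal. The general K3 surface of degree $14$ is a section $G(2,6)\cap\mathbf P(L_9)$ [Mu].

**Proposition 4.** *$(S,\ell)$ is a smooth K3 surface of degree $14$. As $h_0$ varies, these surfaces dominate their moduli space.*

*Proof.* **First step: the quadrics through $Y$.** The threefold $Y$ spans $\mathbf P^8$. Indeed, a hyperplane containing $Y$ cannot contain $\mathbf P(\Lambda_0)$, since $Y\to\mathbf P^3$ is onto. It would cut the above $\mathbf P^5$ in a $\mathbf P^4$, where our quadrics would define a finite scheme of length at least $14+4$. This exceeds the Bézout bound $16$.

So $Y\subset\mathbf P^8$ is the isomorphic projection of its anticanonical model from a point $o\in\mathbf P(L_{10})$. The quadrics containing it are the Plücker quadrics singular at $o$, that is, the annihilator of $o\wedge L_{10}\subset\wedge^4\mathbf C^6$. Suppose that $o\wedge m=0$ with $0\ne m\in L_{10}$. Then $o$ has rank four and $o,m$ lie in a common $\wedge^2\mathbf C^4$. So $o$ lies on a secant or tangent line, which is impossible.

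Hence the quadrics through $Y$ form a space of dimension five, spanned by the components of $Q$. In particular they all vanish on $\Gamma$. They have no linear syzygy, because their differentials are independent at a general point of $Y$, and $Y$ spans.

By (4), $z=Q'/b$ is a section of $\mathcal O_Y(1)$. It is not a linear form, since otherwise $Q'-zb$ would vanish on $\Gamma$. Thus $H^0(\mathcal O_Y(1))=\Lambda^*\oplus\mathbf Cz$.

**Second step: $S$ is general in $|-K_Y|$.** On $Y\cap\Pi_1$, the form $h_0$ factors through the last quotient $\mathbf Cv$ of $F_v$. It thus defines a section of $\mathcal O_Y(1)$, which extends to $Y$. Changing $h_0$ with $k$ fixed adds an arbitrary linear form to this section. So we only need to show that the section is never zero.

For $v\in P$ and $s\in\Delta\otimes R_1$, the Clifford product $v(v''s-2v's')$ has vanishing second derivative and is killed by $v$. So it belongs to $F_v$. If the section were zero, the quadrics $v\mapsto h_0(v(v''s-2v's'))$ would vanish on $Y$, hence on $\Gamma$.

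At the point $v=u_1t+u_2t^2$ of $\Gamma$, the product equals $2t\,u_1u_2s(0)$. Taking $s(0)\in\wedge^5U^*\otimes B^*$ gives $u_1u_2\beta_1=0$, contrary to Lemma 6.

**Third step: $Y$ has at least $14$ moduli.** The automorphism group $\mathsf G$ of the pair $(\mathbf P^1,\mathcal U)$ has dimension $25+4+20+3=52$. Let $k_\tau$ be a holomorphic family of general forms along which $Y\subset\mathbf P(\Lambda)$ is projectively constant. We claim that it stays in one $\mathsf G$-orbit.

Identify the spaces $\Lambda_\tau$ so that $Y$ is constant. By the first step, $\mathcal B$ is constant. By Lemma 6, $\Gamma$ cannot move in $\mathcal B$, and the tangent spaces of $\mathcal B$ along $\Gamma$ determine $b$ up to $GL(B)\times SL_2$. Using also $GL(U)$, we may assume that $b$ and $Q$ are constant.

Now $z_\tau=cz+\lambda$, with $c\ne0$ and $\lambda\in\Lambda^*$. The components of $Q'_\tau-cQ'-\lambda b$ vanish on $Y$, so they are combinations of those of $Q$. Substituting into (3) gives
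$$(u_\tau-cu-\nu(b))\,Q=0\qquad\text{for some }\nu\in\operatorname{Hom}(B,U)\otimes R_1.$$
There are no linear syzygies, so $u_\tau=cu+\nu(b)$.

After acting by $\mathsf G$, the subvariety $Y\subset\Pi$ is therefore constant. Its span $\Lambda$ determines $\alpha$ up to a scalar by Lemma 5, and then determines $\beta$. Finally, the vanishing of $Q$ on $Y$ determines $\gamma$. This proves the claim.

The embedded threefolds $Y\subset\mathbf P^8$ thus have at least $75-52=23$ moduli. The centre $o$ accounts for at most nine of them.

**Fourth step.** The spaces $L_{10}$ that occur contain a dense open subset of either $G(10,15)$ or a divisor in it. The spaces containing a given $L_9$ form a $\mathbf P^5$, which meets every divisor. For general $L_9$ it meets that open subset, by Kleiman's transversality theorem. With the second step, this proves dominance. ∎

## 6. Nodal hyperplane sections

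**Lemma 7.** *The Hessian of $h_0$ at $x$ is nondegenerate. Hence the dual variety $X^*$ is a hypersurface, with tangent hyperplane $x^\perp$ at its general point $h_0$.*

*Proof.* The second fundamental form of $S_{14}$ shows that the Hessian is $\theta\mapsto k(\theta^2)$ on $T_xX=H^0(\wedge^2\mathcal U^*)$. Write $\theta=\psi+\chi+r\epsilon^*$, with $\psi\in\wedge^2U^*$, $\chi=(\chi_1,\chi_2)\in(U^*\otimes R_1)^2$ and $r\in R_2$. Up to nonzero constants in each term, the form is
$$\alpha(r\psi)+\alpha(\chi_1\chi_2)+\beta(\psi\chi)+\gamma(\psi^2).$$
The first term allows us to drop $r$ and to restrict $\psi$ to the seven-dimensional space $\alpha^\perp$. There the rank six form $\gamma(\psi^2)$ has a one-dimensional kernel $\mathbf C\psi_0$.

The skew form $\alpha(\chi_1\chi_2)$ on $U^*\otimes R_1$ is nondegenerate. Indeed, for the invariant $\alpha$ it is given by the mixed Casimir operator on $R_4\otimes R_1=R_5\oplus R_3$, whose eigenvalues are $1$ and $-3/2$.

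Eliminating $\chi$ adds to $\gamma(\psi^2)$ the inverse skew form, evaluated on the two $B$-components of $\iota_\psi\beta$. For $\psi=\psi_0$, these components are arbitrary vectors in a subspace of dimension at least six of a symplectic space of dimension ten. So we can choose $\beta$ to make the new term nonzero at $\psi_0$. A small multiple of this $\beta$ gives a nondegenerate form. ∎

Choose $h'$ with $h'(x)\neq0$, and let $\mathcal W=\{(v,\tau):(v,h_0+\tau h')\in\mathcal Z\}$.

**Lemma 8.** *$\mathcal W$ is a smooth fivefold along $S$, and $S$ is a nondegenerate critical manifold of $\tau$. Over $S\cap\Pi_1$, its normal bundle with the Hessian of $\tau$ is $\mathcal T^\perp/\mathcal T$, where $\mathcal T\subset T_xX\otimes\mathcal O$ is isotropic for the Hessian of $h_0$.*

*Proof.* The points $l^2u$ of $\Pi$ have $b=0$, so they are not on $S$. The other singular points of $\mathcal Z$ do not dominate $X^*$, by Lemma 4. So $\mathcal Z$ is smooth along $S$.

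Apply generic smoothness to a resolution of the closure of the union of the surfaces $S$ over $X^*$. It shows that, along $S$, the image of the differential of $\mathcal Z\to\mathbf A$ contains $x^\perp$. Hence $\mathcal W$ is smooth there.

Let $v\in S\cap\Pi_1$. Near $(x,v)$, the universal cycle $\{(x',v'):x'\in C_{v'}\}$ is open in a $\mathbf P^{18}$-bundle over $X$. The differential of its projection to $P_1$ has kernel $\mathcal T_v$, of dimension $15=51-36$. So this projection is a submersion.

On the pull-back of the universal cycle to $\mathcal W$ we have $\tau=-h_0(x')/h'(x')$. Thus $\tau$ is critical at $v$, and its Hessian is pulled back by the natural map $T_v\mathcal W\to\mathcal T_v^\perp/\mathcal T_v$. The kernel of this map is $T_v\mathcal W\cap T_v\Pi=T_vS$, and its target has dimension three. So it is onto.

The normal Hessian is therefore nondegenerate outside the finite set $S\setminus\Pi_1$. Its degeneracy locus is a divisor, so it is empty. ∎

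Put $\tau=\sigma^2$. Near $S$ the total space now has transversal threefold nodes. Since $S$ is simply connected, we can choose a ruling and obtain a small resolution. This gives a smooth family, whose central fibre contains the conic bundle $D\to S$ defined by the normal Hessian. We have $D|_D=K_{D/S}$.

By Proposition 2 and Hartogs' theorem, $\omega$ extends across $D$ as a relative symplectic form. Its restriction to the threefold $D$ is nonzero, so it is the pull-back of a symplectic form $\omega_S$ on $S$. Transporting a neighbourhood of $D$ to a nearby fibre $Z=P_H$, we get a differentiable embedding $D\subset Z$. As $\sigma\to0$, the class of $\omega|_D$ tends to that of $\omega_S$.

Over $S\cap\Pi_1$, a point of $D$ is an isotropic $16$-plane $\mathcal T'\supset\mathcal T$ in $T_xX$, and $\mathcal T'/\mathcal T=\mathcal O_D(D)$. The determinant of the tautological bundle on $OG(16,33)$ is a square. By (2), there is thus an integral class $\xi$ on $D$ with
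$$2\xi=\ell+D|_D,\qquad H^2(D,\mathbf Z)=H^2(S,\mathbf Z)\oplus\mathbf Z\xi.$$
We have $\xi\ell^2=-14$. From $\ell K_{D/S}^2=0$ we also get $\xi^2\ell=-14$. Therefore
$$D^4=(2\xi-\ell)^3=8\xi^3+84\neq0.\tag{5}$$

*End of the proof of Theorem 1.*

**Irreducibility.** If $Z$ were not hyperkähler, the Beauville–Bogomolov decomposition would give an étale cover which is an abelian fourfold, or a product of two surfaces, each K3 or abelian. The simply connected manifold $D$ lifts to this cover.

If there is an abelian factor, the projection of $D$ to it is null-homotopic. Then $[D]=0$, contrary to (5).

On a product of two K3 surfaces, $[D]=d_1+d_2$ with $d_1^2d_2^2\neq0$. The form $\zeta\mapsto\int D^2\zeta^2$ is then nondegenerate on $d_1^\perp\oplus d_2^\perp$, which has rank $42$. But this form factors through $H^2(D)$, which has rank $23$. So $Z$ is hyperkähler.

**Deformation type.** Let $q$ be the Beauville–Bogomolov form. By (5), $q(D)\ne0$, so the Fujiki relation shows that $\int D^2\zeta^2$ is nondegenerate. Hence $H^2(Z,\mathbf Q)\to H^2(D,\mathbf Q)$ is injective.

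Its image contains $\ell$ and $D$. Its complexification contains $\omega_S$, so the image contains the transcendental lattice of $S$. By Proposition 4 we may take $S$ of Picard number one. The map is then an isomorphism, and $b_2(Z)=23$. By [FWZ, Theorem 1.1], every hyperkähler fourfold with $b_2=23$ is of $K3^{[2]}$ type.

**Square.** Now $q$ is even, of discriminant $2$, and $\int\zeta^4=3q(\zeta)^2$. From $D\ell^3=0$ and $D^2\ell^2=-28$ we get $q(D,\ell)=0$ and $q(D)q(\ell)=-28$. If $q(\ell)=2$, then $h^0(\ell)=6$ and $Z$ would be a hypersurface in $\mathbf P^5$. Hence
$$q(\ell)=14,\qquad q(D)=-2.$$
Computing $\int\zeta D\ell^2$ and $\int D^2\zeta^2$ on $D$ now identifies $(D^\perp,q)\otimes\mathbf Q$ isometrically with $H^2(S,\mathbf Q)$.

**Divisibility.** The lattice $H^2(S,\mathbf Z)\oplus\mathbf ZD$ has discriminant $2$ and index two in $H^2(D,\mathbf Z)$. So $H^2(Z,\mathbf Z)$ also has index two. For $\zeta\in H^2(S,\mathbf Z)$,
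$$q(\zeta+m\xi)=\zeta^2+m\,\zeta\ell+3m^2\equiv m(m+\zeta\ell)\pmod2.$$
Being even, $H^2(Z,\mathbf Z)$ is defined either by $m\equiv0$ or by $m\equiv\zeta\ell$.

In the first case $D$ has divisibility two. On a fourfold of $K3^{[2]}$ type, a primitive class $\delta$ of divisibility two satisfies $\zeta^2-\zeta\delta\in2H^4(Z,\mathbf Z)$ for all integral $\zeta$ [Sh, §2]. Take $\zeta\in H^2(S,\mathbf Z)$ with $\zeta\ell=1$. On $D$, the class $\zeta^2-\zeta D$ is congruent modulo $2$ to the class of a fibre of $D\to S$. This class is not divisible by two, since $\xi$ has degree $-1$ on it. So the first case is impossible.

In the second case $q(\ell,\zeta+m\xi)=\zeta\ell+7m$ is always even. So $\ell$ has divisibility two.

**Local completeness.** Let $h_0$ vary in a small open subset of the cone over $X^*$. The period $[\omega|_D]\in\mathbf P(H^2(D,\mathbf C))$ depends holomorphically on $(h_0,\sigma)$. For $\sigma=0$, Proposition 4 shows that it covers an open subset of the $19$-dimensional section of the polarized period domain by $D^\perp$.

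For $\sigma\ne0$, the period does not lie in $D^\perp$. Indeed, on a fourfold of $K3^{[2]}$ type, an ample class is never orthogonal to an algebraic class of square $-2$ [DM, Theorem 5.1]. So the period map has generic rank $20$. The rational map $\mathbf A\dashrightarrow\mathcal M_{14}^{(2)}$ is therefore dominant. ∎
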